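# The Baum–Connes conjecture for foliations of codimension one and the Bott–Dirac operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Baum–Connes conjecture with coefficients for every smooth foliation of codimension one whose holonomy groupoid is Hausdorff, and in particular for every real-analytic one. We also prove that these groupoids are $K$-amenable. The main tool is a weighted Bott–Dirac operator on an infinite-dimensional space, used as a genuine unbounded Kasparov module. It allows us to replace the proper affine action in the theorems of Higson–Kasparov and Tu by the absence of certain rigid measures.

**Contents.** 1. Introduction. 2. Unbounded equivariant Kasparov modules. 3. The holonomy groupoid and the problem. 4. Two constructions of families. 5. Rigid measures and the vanishing theorem. 6. Assembly maps.

## 1. Introduction

The Baum–Connes conjecture has its origin in the index theory of foliations [BC, Con]. Let $(M,\mathcal F)$ be a foliated manifold with holonomy groupoid $G$. The conjecture says that the assembly map
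$$\mu_A:K^{\rm top}_*(G;A)\to K_*(A\rtimes_rG)$$
is bijective for $A=C_0(M)$. The conjecture with coefficients says the same for every separable $G$-$C^*$-algebra $A$. There are counterexamples in which $G$ is not Hausdorff [HLS]. For Hausdorff $G$, as far as we know, even the lowest codimension has been open.

**Problem 1.1.** Prove the Baum–Connes conjecture for foliations of codimension one with Hausdorff holonomy groupoid.

The strongest general result on this problem is Tu's extension of the Higson–Kasparov theorem [HK].

**Fact 1.2** ([Tu]). *Let $G$ be a second countable, locally compact Hausdorff groupoid with a Haar system. Suppose that $G$ acts properly on a continuous field of affine Hilbert spaces, as every amenable $G$ does. Then $C_0(G^{(0)})$ is a retract in $KK^G$ of a proper $G$-algebra, and $G$ satisfies the conjecture with coefficients.*

Our main result needs no such action.

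**Theorem 1.3.** *Let $\mathcal F$ be a smooth foliation of codimension one on a manifold without boundary, and suppose that its holonomy groupoid $G$ is Hausdorff. For every separable $G$-$C^*$-algebra $A$, the map $\mu_A$ is bijective, and $A\rtimes_{\max}G\to A\rtimes_rG$ is a $KK$-equivalence. In particular, this holds whenever $\mathcal F$ is transversely real-analytic.*

We assume neither compactness nor orientability. The same proof applies to group actions.

**Theorem 1.4.** *The conclusions of Theorem 1.3 hold for the transformation groupoid of any countable group of $C^1$-diffeomorphisms of the line or the circle.*

Let us describe the difficulty. The earlier work in codimension one treats foliations with simple dynamics: those without holonomy [Nat], those almost without holonomy [HM], and those built from Reeb components [Tor]. Some of these are not Hausdorff, and our theorem does not cover them. By contrast, every finitely generated group of analytic diffeomorphisms of the circle occurs in Theorem 1.3, through its suspension. We know of no proper affine action in this generality. Even for subgroups of $PSL_2(\mathbb R)$, the known construction is arithmetic [GHW].

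Our starting point is Takata's Dirac element [Tak]. In [HKT, HK], the Bott–Dirac operator of an infinite-dimensional space gives an asymptotic morphism. Takata fixes weights which make its resolvent compact, and he allows the group to move it by bounded operators. Functions on the space then act on the boson–fermion Fock space with bounded commutators. The outcome is a genuine unbounded Kasparov module, whose exterior products are given by a formula.

His group acts by translations, and he points out that a non-trivial linear part obstructs the construction. We remove this obstruction by keeping only the states with at most $n$ quanta. The role of the functions is then played by mean-field observables, which commute in the limit $n\to\infty$, as in [Stø].

With such modules we can use many infinite-dimensional spaces in succession. The square of the operator, minus the squares of its equivariance errors, is additive under exterior products. Hence the Hahn–Banach theorem applies, much as in the duality between embeddings and Poincaré inequalities [Ost, Tes]. Either the obstruction to the conjecture vanishes, or there is a measure with a form of Zimmer's property (T) [Zim, AD].

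From such a measure we extract a locally compact group, which is close to a resolution in the sense of Cornulier [Cor]. In dimension one this group cannot exist, by theorems of Thurston, Lie and Guentner–Higson–Weinberger. The conflict between property (T) and one-dimensional dynamics is familiar from [Nav].

Section 2 prepares the Kasparov modules. Section 3 reduces the problem to an operator inequality. Section 4 contains the Bott–Dirac construction, and Section 5 proves the inequality. Section 6 deduces Theorems 1.3 and 1.4.

**Remarks 1.5.** We use the following conventions.

(1) $\Gamma$ is a countable group, and representations are unitary and separable. Tensor products of operators are graded. Inner products are linear in the second variable.

(2) $\mathbb B(\mathcal E)$ and $\mathbb K(\mathcal E)$ denote the adjointable and the compact operators on a Hilbert module. We write $g(D)=gDg^{-1}$. An inequality involving $D^2$ is an inequality of forms on $\operatorname{dom}D$.

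(3) Equivariance of measurable maps is understood almost everywhere. The norm of a measure is its total variation.

## 2. Unbounded equivariant Kasparov modules

In this section we fix the class of modules we use, and we introduce the element which measures the failure of the conjecture.

### 2.1. Cycles

Let $B$ be a separable, trivially graded $\Gamma$-$C^*$-algebra.

**Definition 2.1.** A *cycle* over $B$ is a countably generated, graded, $\Gamma$-equivariant Hilbert $B$-module $\mathcal E$, together with an odd regular self-adjoint operator $D$ with compact resolvent. We require that each $g\in\Gamma$ preserves $\operatorname{dom}D$ and that $g(D)-D$ is bounded.

Put $\beta(t)=\max(-1,\min(t,1))$. For bounded self-adjoint $k$, the operator $\beta(D+k)-\beta(D)$ is compact and norm-continuous in $k$. This follows from the resolvent identity and the usual integral formula for $t(1+t^2)^{-1/2}$. So a cycle has a class $[\mathcal E,\beta(D)]\in KK^\Gamma(\mathbb C,B)$, which bounded odd perturbations do not change.

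If $(H,D')$ is a cycle over $\mathbb C$, then $(H\otimes\mathcal E,D'\otimes1+1\otimes D)$ is a cycle representing the exterior product [BJ]. See also [Tak, Section 2.2].

**Lemma 2.2.** *Let $F$ be an odd self-adjoint unitary on $\mathcal E$ such that every $g(F)-F$ is compact. Let $S\subset\Gamma$ be finite, let $\mathcal T\subset\mathbb K(\mathcal E)$ be compact, and let $\varepsilon>0$. There is an even positive regular operator $h$, commuting with $F$, such that $(\mathcal E,Fh)$ is a cycle of class $[\mathcal E,F]$ and*
$$\|s(Fh)-Fh\|\le\varepsilon\quad(s\in S),\qquad \|kh\|\le\varepsilon\quad(k\in\mathcal T).$$

*Proof.* Choose an even, strictly positive contraction $a\in\mathbb K(\mathcal E)$ commuting with $F$. We use the convexity argument for quasi-invariant approximate units [Kas, Lemma 1.4]. It gives continuous functions $\phi_j:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ on $[1/j,1]$, such that $u_j=\phi_j(a)$ satisfies
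$$\|g(u_j)-u_j\|+\|(g(F)-F)(1-u_j)\|\le2^{-j}\varepsilon,\qquad\|k(1-u_j)\|\le2^{-j}\varepsilon .$$
Here $k\in\mathcal T$, and $g$ runs through $S$ and the first $j$ elements of $\Gamma$.

Put $h=\sum_{j\ge1}(1-u_j)$, on the vectors where the series converges. The function $\sum(1-\phi_j)$ tends to infinity at $0$, so $h$ is regular with compact resolvent. The series for $g(Fh)-Fh$ and for $kh$ converge in norm and give the estimates. Finally, $\beta(Fh)-F=F(\beta(h)-1)$ is compact. ∎

**Lemma 2.3.** *Let $D$ and $D'=D+k$ be invertible regular self-adjoint operators, with $k$ bounded. If $\|kD^{-1}\|\le\varepsilon$ and $\|kD'^{-1}\|\le\varepsilon$, then $\|\operatorname{sgn}D'-\operatorname{sgn}D\|\le\varepsilon$.*

*Proof.* Using a faithful representation of $B$, we may work on a Hilbert space. The square of the norm of $|D'|^{-1/2}k|D|^{-1/2}$ is the spectral radius of $|D'|^{-1}k\,|D|^{-1}k$, which is at most $\varepsilon^2$. Moreover,
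$$\operatorname{sgn}D'-\operatorname{sgn}D=-\frac1\pi\int_{\mathbb R}(D'+it)^{-1}k(D+it)^{-1}dt .$$
Now apply the Cauchy–Schwarz inequality, together with the identity $\frac1\pi\int\||D|^{1/2}(D\pm it)^{-1}\xi\|^2dt=\|\xi\|^2$ and its analogue for $D'$. ∎

### 2.2. The obstruction element

**Fact 2.4** ([MN]). *There is an exact triangle $\mathsf P\to\mathbb C\xrightarrow{\iota}\mathsf N$ in $KK^\Gamma$ with the following properties.*

1. *$\mathsf P$ lies in the localizing subcategory generated by the algebras induced from finite subgroups.*
2. *$\mathsf N$ is $KK^H$-equivalent to $0$ for every finite subgroup $H$.*
3. *$\mathsf P\otimes\mathsf N\cong0$. Hence $\iota\otimes1_{\mathsf N}$ is invertible.*

The element $\iota$ becomes trivial over a proper space, in the following concrete sense.

**Lemma 2.5.** *Let $P$ be a second countable, locally compact, proper and cocompact $\Gamma$-space. There are a graded equivariant Hilbert $\mathsf N$-module $\mathcal E$ and a norm-continuous equivariant map $p\mapsto F_p$ from $P$ to the odd self-adjoint unitaries on $\mathcal E$, such that all $F_p-F_{p'}$ are compact and $[\mathcal E,F_p]=\iota$.*

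*Proof.* Represent $\iota$ by a bounded Kasparov module $(\mathcal E,F)$ with $F=F^*$. After adding a degenerate module, $\mathcal E$ contains $\ell^2(\Gamma)\otimes\mathsf N$. Let $\mathfrak M$ be the algebra of norm-continuous equivariant maps $P\to\mathbb B(\mathcal E)$, and let $\mathfrak J$ be the ideal of maps into $\mathbb K(\mathcal E)$. We regard both as ungraded.

The space $P$ is covered by finitely many open sets $\Gamma\times_HO$ with $H$ finite. An invariant open subset of one of them defines an ideal of $\mathfrak J$ of the form $C_0(O',\mathbb K(\mathcal E))^H$. This ideal is Morita equivalent to $C_0(O',\mathsf N)\rtimes H$, whose $K$-theory vanishes by Fact 2.4(2). The Mayer–Vietoris sequence gives $K_*(\mathfrak J)=0$. Hence $K_*(\mathfrak M)\cong K_*(\mathfrak M/\mathfrak J)$.

Take a cut-off function $\chi$ on $P$, and put $F'_p=\sum_g\chi(g^{-1}p)g(F)$. Let $e^\pm\in\mathfrak M$ be the grading projections. Modulo $\mathfrak J$, the element $v=e^-F'e^+$ is a partial isometry from $e^+$ to $e^-$.

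By injectivity on $K_0$, there is a partial isometry $v_1$ over $\mathfrak M$ from $e^+\oplus1_m$ to $e^-\oplus1_m$, for some $m\ge1$. Modulo $\mathfrak J$, the product $v_1^*(v\oplus1_m)$ is a unitary in a full corner. By surjectivity on $K_1$, it lifts to a unitary $u$ of that corner after $m$ is increased. Now add $m$ ungraded copies of $\mathcal E$ to each of $\mathcal E^+$ and $\mathcal E^-$, and put $F_p=(v_1u)(p)+(v_1u)(p)^*$. This is a compact perturbation of the sum of $F$ and a degenerate module. ∎

## 3. The holonomy groupoid and the problem

We first describe the foliation by a group acting on a one-dimensional manifold. Then we state the vanishing theorem and reduce it to an inequality.

### 3.1. The leaf space

**Definition 3.1.** A *tree-like manifold* is a connected, oriented, second countable $C^1$-manifold $\mathcal L$ of dimension one, not necessarily Hausdorff, such that $\mathcal L\setminus\{x\}$ is disconnected for every $x$. An *interval* is an open subset diffeomorphic to $\mathbb R$.

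The complement of $x$ has exactly two components $\mathcal L^+_x$ and $\mathcal L_x^-$, which contain the positive and the negative side of $x$. If $x<y$ in an interval, then $\mathcal L_y^+\cup\{y\}$ is connected and misses $x$. Therefore
$$\mathcal L^+_y\subset\mathcal L^+_x.\tag{3.1}$$

**Assumption 3.2.** The group $\Gamma$ acts by $C^1$-diffeomorphisms on a tree-like manifold $\mathcal L$. Every infinite finitely generated subgroup which fixes a point has a finite index subgroup mapping onto $\mathbb Z$. Moreover, $\ell:T\to\mathcal L$ is a local diffeomorphism from a second countable Hausdorff manifold, and
$$\mathcal G=\{(x,g,y)\in T\times\Gamma\times T\mid\ell(x)=g\ell(y)\}.$$

This is a Hausdorff étale groupoid over $T$, with the cocycle $c(x,g,y)=g$.

**Proposition 3.3.** *In Theorem 1.3, suppose that the manifold $M$ is connected. Then $G$ is Morita equivalent to a groupoid $\mathcal G$ as in Assumption 3.2.*

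*Proof.* We use two classical theorems.

- Haefliger [Hae], [CL, Chapter VI]: if a $C^2$-foliation of codimension one has a null-homotopic closed transversal, then some holonomy germ is non-trivial but is the identity on one side.
- Thurston [Thu]: a non-trivial finitely generated group of germs of orientation-preserving $C^1$-diffeomorphisms of $(\mathbb R,0)$ maps onto $\mathbb Z$.

Let $\Gamma$ be the quotient of $\pi_1(M)$ by the normal subgroup generated by the leafwise loops with trivial holonomy. Let $\widehat M$ be the corresponding cover. Then $\pi_1(\widehat M)$ is normally generated by leafwise loops with trivial holonomy. In particular, the lifted foliation is transversely orientable.

We claim that it has no closed transversal. Otherwise there is a smooth map $\phi:\Sigma\to\widehat M$, where $\Sigma$ is a disc with finitely many holes, with two properties. The outer boundary is mapped to a closed transversal, and a collar of each hole is mapped to a leafwise loop with trivial holonomy. Extend $\phi$ slightly beyond the outer boundary.

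The flow of a transverse vector field thickens $\phi$ to a map $\Sigma\times(-a,a)\to\widehat M$ transverse to the foliation. The pulled-back foliation has a first integral near each collar in $\Sigma\times\{0\}$. After a fibrewise change of the last coordinate and a decrease of $a$, it is horizontal over smaller collars. We extend it horizontally over the holes.

The resulting foliation has a null-homotopic closed transversal. Its leafwise loops can be pushed off the added discs, so its holonomy germs are holonomy germs of $\mathcal F$. By Haefliger's theorem, a non-trivial germ is a limit of trivial ones. This is impossible when $G$ is Hausdorff, which proves the claim.

Consequently, each leaf of $\widehat M$ meets each transverse arc at most once. These arcs are therefore charts of the leaf space $\mathcal L$ of $\widehat M$, and every leaf is a closed co-oriented hypersurface. The intersection number with a leaf vanishes on leafwise loops, hence on $\pi_1(\widehat M)$. So every leaf separates $\widehat M$, and $\mathcal L$ is tree-like.

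Let $T$ be a complete transversal which is a disjoint union of open arcs. Lifting the arcs to $\widehat M$ gives $\ell:T\to\mathcal L$. A leafwise path from $y$ to $x$ determines $g\in\Gamma$ with $\ell(x)=g\ell(y)$, and its holonomy is the germ of $\ell^{-1}g\ell$. By the definition of $\Gamma$, two such paths have the same holonomy exactly when they determine the same $g$. Hence the restriction of $G$ to $T$ is $\mathcal G$.

For the same reason, the stabilizer of a point of $\mathcal L$ embeds in the group of germs at that point. Thurston's theorem applies to its orientation-preserving subgroups. ∎

From here until the end of Section 5, Assumption 3.2 is in force. We use Le Gall's theory $KK^{\mathcal G}$ [LeG]. The cocycle gives a functor $c^*:KK^\Gamma\to KK^{\mathcal G}$ with $c^*B=C_0(T,B)$.

**Theorem 3.4** (Vanishing theorem). *$c^*\mathsf N\cong0$ in $KK^{\mathcal G}$.*

### 3.2. The problem

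An *edge* is a triple $(g,\alpha,\sigma)$. Here $g\in\Gamma$, the map $\alpha$ is a homeomorphism between open subsets of $T$ with $\ell(x)=g\ell(\alpha x)$, and $\sigma\ge0$ is continuous with compact support in the domain of $\alpha$.

Fix finitely many edges $(g_i,\alpha_i,\sigma_i)$. Fix a compact set $X\subset T$ containing all $\operatorname{supp}\sigma_i$ and $\alpha_i(\operatorname{supp}\sigma_i)$, and a finite symmetric set $S\subset\Gamma$ containing $1$ and all $g_i$.

Let $Y$ be a compact metrizable $\Gamma$-space. For a function $f$ on $Z=X\times Y$, whose values are vectors or operators on which $\Gamma$ acts, put
$$\delta_if(x,y)=\sigma_i(x)\bigl(g_i(f(\alpha_ix,g_i^{-1}y))-f(x,y)\bigr).$$

**Definition 3.5.** A *family* over $Z$ is a map $D(z)=D+k(z)$, where $(\mathcal E,D)$ is a cycle and $k$ is a norm-continuous map into the bounded odd self-adjoint operators. Its class is the class of $(\mathcal E,D)$. We put
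$$QD(z)=D(z)^2-\sum_i(\delta_iD(z))^2 .$$
A continuous real function $q$ on $Z$ is *attained* if some family of class $\iota$ satisfies $QD(z)\ge q(z)$ for all $z$.

The operators $\delta_iD(z)$ are bounded and continuous in $z$. If $q$ is attained, so are its positive multiples and all smaller functions.

**Proposition 3.6.** *Suppose that, for every choice of the edges and of $X$, the constant function $1$ on $X$ is attained. Then Theorem 3.4 holds.*

*Proof.* Exhaust $\mathcal G$ by compact symmetric sets $K_n$. Choose edges such that every element of $K_n$ is of the form $(x,g_i,\alpha_ix)$ with $\sigma_i(x)\ge n$. Take a family $D_n$ on a module $\mathcal E_n$, over the corresponding set $X_n$, with $QD_n\ge1$. Extend its bounded part continuously to $T$, and put $F_n(x)=\beta(D_n(x))$. Then $(C_0(T,\mathcal E_n),F_n)$ represents $\jmath=c^*\iota$.

We have $F_n^2=1$ on $X_n$. Apply the inequality $QD_n\ge1$ at $(x,g,y)\in K_n$ and at its inverse. Lemma 2.3 then gives
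$$\|g(F_n(y))-F_n(x)\|\le1/n .$$
Hence the direct sum of these modules is a Kasparov module over $c^*(c_0\otimes\mathsf N)$, where $c_0=C_0(\mathbb N)$. We omit $c^*$ from the objects. We have obtained a morphism $\xi:\mathbb C\to c_0\otimes\mathsf N$ in $KK^{\mathcal G}$, all of whose coordinates equal $\jmath$.

The rest is the familiar argument that a product of two phantom maps is zero. Let $\xi'$ be any morphism with the same property, and let $m:c_0\otimes c_0\to c_0$ be the multiplication. The morphisms $m\circ(1\otimes\xi')$ and $1\otimes\jmath$ from $c_0$ to $c_0\otimes\mathsf N$ agree on each summand of $c_0$. Since $c_0$ is a coproduct, they are equal. Therefore $m\circ(\xi\otimes\xi')=\xi\otimes\jmath$. By symmetry, it also equals $\jmath\otimes\xi'$, with the factor $c_0$ moved to the front. So $\jmath\otimes\xi'$ does not depend on $\xi'$.

Take for $\xi'$ first $\xi$, and then $\xi$ with its first coordinate deleted. Compose with the diagonal embedding of $c_0$ into the compact operators. The two results differ by $\jmath\otimes\jmath$, so $\jmath\otimes\jmath=0$. By Fact 2.4(3), $\jmath=0$. Then $c^*(\iota\otimes1_{\mathsf N})$ is both zero and invertible, and hence $c^*\mathsf N\cong0$. ∎

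From now on, the edges, $X$ and $S$ are fixed. Our problem is to attain the constant function $1$ on $X$.

## 4. Two constructions of families

The first construction gives positivity on a part of $Y$ where the action is essentially proper. The second one removes a factor of $Y$ by means of the Bott–Dirac operator.

### 4.1. Functions with thin support

**Definition 4.1.** A closed set $K\subset Y$ is *thin* if $\sup_{y}\#\{g\in\Gamma\mid gy\in K\}<\infty$.

Translates, finite unions and equivariant preimages of thin sets are thin.

**Proposition 4.2.** *If $u\in C(Y)$ is non-negative and has thin support, then $u-\eta$ is attained over $X\times Y$ for every $\eta>0$.*

*Proof.* We may assume that $u\le1$. Let $\varepsilon=1/r$ with $r\in\mathbb N$, and put
$$\chi(y)=\max\{(1-j\varepsilon)\sqrt{u(gy)}\mid0\le j\le r,\ g\in S^j\}.$$
Then $u\le\chi^2\le1$, and $|\chi(sy)-\chi(y)|\le\varepsilon$ for $s\in S$. Moreover, $\chi$ vanishes outside the thin set $K=S^r\operatorname{supp}u$.

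On $\Gamma\times K$, consider the equivalence relation generated by $(gs,y)\sim(g,sy)$, where $s\in S$ and $y,sy\in K$. By thinness, equivalent points are joined by chains of bounded length. So the relation is closed, and saturations of compact sets are compact. The quotient $P$ is therefore a locally compact Hausdorff, proper and cocompact $\Gamma$-space. (If $K$ is empty, take $P=\Gamma$.) The map $p(y)=[1,y]$ satisfies $p(sy)=sp(y)$ whenever $y,sy\in K$.

Take the operators $F_p$ of Lemma 2.5, and let $F$ be one of them. Apply Lemma 2.2 with $\mathcal T=\{F-F_{p(y)}\mid y\in K\}$, and put
$$D(y)=Fh+\chi(y)F_{p(y)},$$
where the last term is zero outside $K$. This is a family of class $\iota$, and $\|s(D(s^{-1}y))-D(y)\|\le2\varepsilon$ for $s\in S$.

On $K$, the operator $D(y)$ differs from $F_{p(y)}(h+\chi(y))$ by an operator of norm at most $\varepsilon$. Thus $D(y)^2\ge\chi(y)^2-2\varepsilon$ everywhere, and
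$$QD\ge u-2\varepsilon-4\varepsilon^2\sum_i\|\sigma_i\|_\infty^2 .$$
It remains to take $r$ large. ∎

### 4.2. The Bott–Dirac operator with finitely many quanta

Let $W$ be a representation of $\Gamma$, let $Z=X\times Y$, and take $f\in C(Z,W)$ and $\eta>0$. We write $|\delta f|^2=\sum_i\|\delta_if\|^2$.

Apply Lemma 2.2 to the flip on $W\oplus W$. We get a positive operator $h$ on $W$ with compact resolvent, such that all $g(h)-h$ are bounded and
$$\sum_i\|\sigma_i\|_\infty^2\|g_i(h)-h\|^2\le\eta/2 .$$
Our weight is $A=R+h$, where the constant $R>0$ will be chosen in Lemma 4.5.

Let $E$ be the graded representation with $E^+=\mathbb Ce\oplus W$ and $E^-=W$, where $e$ is an invariant unit vector. Let $\partial(z)$ be the odd self-adjoint operator whose part $E^+\to E^-$ is
$$\tau e+v\mapsto Av-\tau f(z).$$
We write $\partial_0$ for the same operator with $f=0$.

Let $H_n$ be the graded symmetric part of $E^{\otimes n}$. Thus
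$$H_n\cong\bigoplus_{j+k\le n}\operatorname{Sym}^jW\otimes{\textstyle\bigwedge^k}W .$$
Write $a_{(j)}$ for an operator $a$ acting in the $j$-th factor. On $H_n$, put
$$M_n(a)=\frac1n\sum_ja_{(j)}\quad(a\text{ even}),\qquad\Phi_n(d)=\frac1{\sqrt n}\sum_jd_{(j)}\quad(d\text{ odd}).$$
Odd operators in different factors anticommute. Hence
$$\Phi_n(d)^2=M_n(d^2),\quad[M_n(a),M_n(a')]=\tfrac1nM_n([a,a']),\quad[\Phi_n(d),M_n(a)]=\tfrac1n\Phi_n([d,a]).\tag{4.1}$$
In particular, $\|\Phi_n(d)\|\le\|d\|$ for bounded self-adjoint $d$, uniformly in $n$.

**Definition-Proposition 4.3.** *The pair $(H_n,\Phi_n(\partial_0))$ is a cycle of class $1\in KK^\Gamma(\mathbb C,\mathbb C)$. We call it the Bott–Dirac cycle with $n$ quanta.*

*Proof.* The operator is a direct summand of a rescaled exterior power of $\partial_0$. So it is self-adjoint with compact resolvent, and $g$ changes it by the bounded operator $\Phi_n(g(\partial_0)-\partial_0)$, which does not depend on $R$.

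It vanishes on the invariant even vector $e^{\otimes n}$. On the orthogonal complement, its square is at least $R^2/n$. Letting the constant $R$ run to infinity, we extend this part to a cycle over the contractible algebra $C_0([R,\infty))$. Hence this part has class zero. ∎

**Remark 4.4.** In an eigenbasis of $A$, with eigenvalues $\lambda_k$, we have $\sqrt n\,\Phi_n(\partial_0)=\sum_k\lambda_k(b_k\psi_k^*+b_k^*\psi_k)$. Here $b_k$ and $\psi_k$ are the bosonic and fermionic annihilation operators. This is the form of the operator in [Tak], where the weights are $\sqrt k$. On the whole Fock space, a bounded change of $A$ changes it by an unbounded operator. This is the reason for the truncation.

Let $\mathfrak A$ be the $C^*$-algebra generated by $1$ and the even compact operators on $E$. Its state space $Y'$ is a compact metrizable $\Gamma$-space. Write $\theta_{v,v'}=v\langle v',\cdot\rangle$, and define $w:Y'\to W$ by
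$$\langle v,w(\rho)\rangle=R\,\rho(\theta_{e,v}).$$
The map $w$ is bounded, weakly continuous and equivariant.

**Lemma 4.5.** *For large $R$, there is a continuous self-adjoint $b:Z\to\mathfrak A$ with $Q\partial(z)\ge b(z)$, such that $t(z,\rho):=\rho(b(z))$ satisfies*
$$t(z,\rho)\ge\tfrac14\|w(\rho)-f(z)\|^2-|\delta f|^2(z)-\eta .\tag{4.2}$$

*Proof.* The operator $\delta_i\partial$ sends $\tau e+v$ to $\sigma_i\cdot(g_i(h)-h)v-\tau\delta_if$. Therefore $\sum_i(\delta_i\partial)^2\le|\delta f|^2+\eta/2$.

Put $f'=RA^{-1}f$ and $p=\theta_{e,e}$. Since $A\ge R$, we have $\|Av-\tau f\|\ge\|Rv-\tau f'\|$. Also $\partial^2\ge R^2$ on $E^-$. Hence
$$\partial^2\ge b_0:=R^2(1-p)+\|f'\|^2p-R(\theta_{f',e}+\theta_{e,f'}).$$
We define $b=b_0-|\delta f|^2-\eta/2$.

The Cauchy–Schwarz inequality for $\rho$ gives $\|w(\rho)\|^2\le R^2\rho(1-p)$. For $R\ge\|f\|_\infty$, it follows that
$$\rho(b_0)=(R^2-\|f'\|^2)\rho(1-p)+\|f'\|^2-2\operatorname{Re}\langle f',w\rangle\ge\|w-f'\|^2-R^{-2}\|f'\|^2\|w\|^2 .$$
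Now use $\|w\|^2\le2\|w-f'\|^2+2\|f'\|^2$, and the fact that $f'\to f$ uniformly as $R\to\infty$. For large $R$, the right hand side is at least $\frac14\|w-f\|^2-\eta/2$. ∎

### 4.3. Elimination of a variable

The following theorem is the analytic core of the paper.

**Theorem 4.6.** *Let $q$ be attained over $Z\times Y'$, and let $\lambda\ge0$. If $q'\in C(Z)$ satisfies $q'(z)<q(z,\rho)+\lambda t(z,\rho)$ for all $(z,\rho)$, then $q'$ is attained over $Z$.*

*Proof.* By compactness we may assume that $\lambda>0$, and by rescaling that $\lambda=1$. Put $\varepsilon=\min(q+t-q')>0$. Let $D(z,\rho)=D+k(z,\rho)$ be a family on $\mathcal E$ of class $\iota$ with $QD\ge q$.

*(1) The new family.* By (4.1), the sequences $(M_n(a))_n$ with $a\in\mathfrak A$ generate a commutative subalgebra of $\prod_n\mathbb B(H_n)^{\rm ev}/\bigoplus_n\mathbb B(H_n)^{\rm ev}$. The maps $M_n$ are unital and positive, so each character of this subalgebra defines a state of $\mathfrak A$. We obtain an equivariant unital $*$-homomorphism from $C(Y')$ to the quotient, which sends the function $\rho\mapsto\rho(a)$ to $[M_n(a)]$.

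Lift it to unital completely positive maps $C(Y')\to\mathbb B(H_n)^{\rm ev}$ by the Choi–Effros theorem, and tensor with the identity. This gives contractions
$$\Theta_n:C(Y',\mathbb B(\mathcal E))\to\mathbb B(H_n\otimes\mathcal E).$$
Together they define an equivariant $*$-homomorphism $\Theta$ into $\mathfrak B=\prod_n\mathbb B(H_n\otimes\mathcal E)/\bigoplus_n\mathbb B(H_n\otimes\mathcal E)$. Put
$$\mathcal D_n(z)=\Phi_n(\partial(z))\otimes1+1\otimes D+\Theta_n(k(z,\cdot)).$$
This is a bounded perturbation of $\mathcal D_n^0=\Phi_n(\partial_0)\otimes1+1\otimes D$. By Definition-Proposition 4.3, it is a family over $Z$ of class $\iota$.

We claim that $Q\mathcal D_n\ge q'$ for large $n$. If not, we pass to a subsequence along which the inequality fails at points $z_n\to z$, and we form $\mathfrak B$ along this subsequence. Put
$$\mathcal R_n=(\mathcal D_n(z_n)+i)^{-1},\qquad\mathcal X_n=\mathcal R_n^*\Bigl(1+q'(z_n)+\sum_i(\delta_i\mathcal D_n(z_n))^2\Bigr)\mathcal R_n .$$
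The inequality at $z_n$ is equivalent to $\mathcal X_n\le1$.

The bounded parts of $\mathcal D_n$ and the maps $\delta_i\mathcal D_n$ are equicontinuous. So we may replace $z_n$ by $z$ in the classes $\mathcal R,\mathcal X\in\mathfrak B$ of these sequences. By the equivariance of $\Theta$,
$$[\delta_i\mathcal D_n(z)]=[\Phi_n(\delta_i\partial(z))\otimes1]+\Theta(\delta_iD(z,\cdot)).\tag{4.3}$$

*(2) Centrality.* Let $\mathfrak B_0$ be the commutant of $\Theta(C(Y'))$ in $\mathfrak B$. It contains the range of $\Theta$. By (4.1), it also contains $[\Phi_n(d)\otimes1]$ for every bounded odd $d$.

Let $a$ be an even finite rank operator built from vectors in $\operatorname{dom}\partial_0$. Then $M_n(a)\otimes1$ preserves $\operatorname{dom}\mathcal D^0_n$, and its commutator with $\mathcal D_n^0$ has norm $O(1/n)$ by (4.1). These operators $a$, together with $1$, span a dense subspace of $\mathfrak A$. Hence $[(\mathcal D_n^0+i)^{-1}]\in\mathfrak B_0$.

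By the resolvent identity, the same holds after any bounded self-adjoint perturbation whose class lies in $\mathfrak B_0$. In particular, $\mathcal R$ and $\mathcal X$ belong to $\mathfrak B_0$.

*(3) Freezing the variable.* Let $\pi$ be an irreducible representation of $\mathfrak B_0$. On the central subalgebra $\Theta(C(Y'))$, it is the evaluation at some $\rho\in Y'$. Consider
$$\mathcal D_n^\rho=\Phi_n(\partial(z))\otimes1+1\otimes D(z,\rho),\qquad J_{i,n}=\Phi_n(\delta_i\partial(z))\otimes1+1\otimes\delta_iD(z,\rho).$$
In each sum the two terms anticommute. By (4.1) and Lemma 4.5,
$$(\mathcal D_n^\rho)^2-\sum_iJ_{i,n}^2=M_n(Q\partial(z))\otimes1+1\otimes QD(z,\rho)\ge M_n(b(z))\otimes1+q(z,\rho).$$
This holds on the algebraic core, and hence on the domain. With $\mathcal R_n^\rho=(\mathcal D_n^\rho+i)^{-1}$, it reads
$$(\mathcal R^\rho_n)^*\Bigl(1+M_n(b(z))\otimes1+q(z,\rho)+\sum_iJ_{i,n}^2\Bigr)\mathcal R_n^\rho\le1 .$$

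Now apply $\pi$. It sends $[M_n(b(z))\otimes1]$ to $t(z,\rho)$. By (4.3), it identifies $[J_{i,n}]$ with $[\delta_i\mathcal D_n(z)]$. By the resolvent identity, it identifies $[\mathcal R_n^\rho]$ with $\mathcal R$. We obtain $\pi(\mathcal X+\varepsilon\mathcal R^*\mathcal R)\le1$.

Since $\pi$ is arbitrary, $\mathcal X+\varepsilon\mathcal R^*\mathcal R\le1$. We also have $\mathcal X\le C\mathcal R^*\mathcal R$ for some $C>0$. Therefore $\mathcal X\le(1+\varepsilon/C)^{-1}$. Thus $\mathcal X_n\le1$ for large $n$, which is a contradiction. ∎

## 5. Rigid measures and the vanishing theorem

We now suppose that the constant function $1$ is not attained. From this we construct first a measure, then a locally compact group, and finally a contradiction.

### 5.1. The dual measure

**Definition 5.1.** Let $\nu$ be an ergodic quasi-invariant probability measure on the unit sphere of a representation $V$. A uniformly bounded sequence of measurable maps $f_n$ into a representation is *asymptotically equivariant* if $gf_n(g^{-1}v)-f_n(v)\to0$ in measure for every $g$. The measure $\nu$ is *rigid* if, for every such sequence, there are equivariant maps $m_n$ with $f_n-m_n\to0$ in measure.

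Let $L^2(\mathcal L)$ be the representation on half-densities. Let $\mathcal U\subset L^2(\mathcal L)$ be the open invariant set of those $m$ which satisfy $\int_I|m|^2>\frac9{10}\|m\|^2$ for some interval $I$.

**Proposition 5.2.** *Suppose that $1$ is not attained over $X$. Then there is a rigid measure which admits an equivariant map to $\mathcal U$, but no non-zero equivariant map to $\ell^2(\Gamma)$.*

*Proof.* Let $W$ be the direct sum of $\ell^2(\Gamma)$, $L^2(\mathcal L)$ and a faithful representation of $C^*_{\max}(\Gamma)$.

*(1) Duality.* Put $Z_0=X$. Given $Z_{j-1}$ and $f_j\in C(Z_{j-1},W)$, apply Section 4.2 with $\eta=1/j$. Call the resulting objects $Y_j$, $w_j$ and $t_j$, and put $Z_j=Z_{j-1}\times Y_j$. We arrange that each member of a countable dense subset of each $C(Z_i,W)$ occurs infinitely often among the $f_j$. Let $Z=X\times\prod_jY_j$.

Consider the convex cone in $C(Z,\mathbb R)$ of the functions $u+\sum_{i\le j}\lambda_it_i$. Here $\lambda_i\ge0$, and $u\ge0$ is a function on $Y_1\times\dots\times Y_j$ with thin support.

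Suppose that one of them is bounded below by $a>0$. Choose $a>a_j>\dots>a_0>0$, and put $q_k=a_k-\sum_{i\le k}\lambda_it_i$ on $Z_k$. Since $q_j\le u-(a-a_j)$, Proposition 4.2 shows that $q_j$ is attained. Since $q_{k-1}<q_k+\lambda_kt_k$, Theorem 4.6 shows inductively that $q_0=a_0$ is attained. This contradicts the hypothesis.

So the cone contains no strictly positive function. By the Hahn–Banach theorem, there is a probability measure $\mu$ on $Z$ with $\int t_j\,d\mu\le0$ and $\int u\,d\mu=0$ for all $j$ and $u$. By (4.2) and density, every bounded Borel map $f:Z\to W$ satisfies
$$\inf_j\int\|f-w_j\|^2d\mu\le4\int|\delta f|^2d\mu .\tag{5.1}$$

*(2) Two components of $w_j$.* Let $v$ be a standard basis vector of $\ell^2(\Gamma)$, and let $\varepsilon>0$. The function $(|\langle v,w_j\rangle|-\varepsilon)_+$ has thin support, because $w_j$ is bounded and equivariant. Hence the $\ell^2(\Gamma)$-component of each $w_j$ vanishes $\mu$-almost everywhere.

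Choose, in a Borel way, an interval around each $p\in\mathcal L$, with a coordinate $t\in\mathbb R$ centred at $p$. Consider the unit vectors
$$\phi_n(p)=(2n)^{-1/2}\,1_{\{e^{-2n}<|t|<e^{-n}\}}\,|dt/t|^{1/2}\in L^2(\mathcal L).$$
Let $\gamma$ be a germ of a $C^1$-diffeomorphism of $(\mathbb R,0)$. As $t\to0$, the ratio $t\gamma'(t)/\gamma(t)$ tends to $1$, and $\log|\gamma(t)/t|$ stays bounded. Hence $g\phi_n(g^{-1}p)-\phi_n(p)\to0$ for all $g$ and $p$.

Apply (5.1) to $\phi_n\circ\ell$. The right hand side tends to $0$ by dominated convergence. So the $L^2(\mathcal L)$-component of some $w_j$ lies in $\mathcal U$ with positive probability.

*(3) Ergodicity.* Push $\mu$ forward to $V=W^{\oplus\infty}$ by $(\varepsilon_jw_j)_j$, with sufficiently small $\varepsilon_j>0$, and keep the name $\mu$. Each $w_j$ is now an equivariant linear map on $V$. Put $e_f(v)=\sum_{s\in S}\|sf(s^{-1}v)-f(v)\|^2$. By (5.1), there is a constant $C$ such that every bounded Borel map $f:V\to W$ satisfies
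$$\inf_{m\text{ equivariant}}\int\|f-m\|^2d\mu\le C\int e_f\,d\mu .\tag{5.2}$$
If $f$ takes values in $\ell^2(\Gamma)$, then (2) shows that this holds with $m=0$.

Let $\nu$ be a convex combination of all the translates $g_*\mu$, with positive coefficients. The equivariant maps define a closed subspace of $L^2(\mu;W)$. The projection $\Pi$ onto it commutes with the indicator function of every invariant set $B$. Applying (5.2) to $1_Bf$ gives
$$\int_B\|f-\Pi f\|^2d\mu\le C\int_Be_f\,d\mu ,$$
and similarly without $\Pi f$ in the case of $\ell^2(\Gamma)$.

Disintegrate $\mu$ along the ergodic decomposition of $\nu$. Let $f$ run through the simple maps over a countable generating algebra, with values in a countable dense set. We see that both inequalities hold for almost every component, first for these $f$ and then for all $f$ by density.

Choose a component on which the map found in (2) takes values in $\mathcal U$, and call the normalized measures $\mu\ll\nu$ again. The norm $\|v\|$ is now a non-zero constant, which we scale to $1$. An equivariant map to $\ell^2(\Gamma)$ has constant norm and satisfies $e_f=0$, so it vanishes.

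*(4) Rigidity.* Put $\mu'=\sum_{s\in S}s_*\mu$. For any representation $V'$, define bounded operators on $L^2(\mu';V')$ by
$$df=(sf(s^{-1}\cdot)-f)_{s\in S}\in L^2(\mu;V')^S,\qquad d_gf=gf(g^{-1}\cdot)-f\in L^2(\mu\wedge g_*\mu;V').$$
For $V'=W$, the inequality (5.2) and the triangle inequality give
$$\operatorname{dist}(f,\ker d)\le C'\|df\|,\qquad\|d_gf\|^2\le4C\|df\|^2 .$$
The first inequality is a spectral gap for $d^*d$. The operators $d^*d$ and $d_g^*d_g$ come from fixed elements of $\mathbb B(L^2(\mu'))\otimes_{\min}C^*_{\max}(\Gamma)$. This algebra acts faithfully when $V'=W$. Hence both inequalities hold for every $V'$.

By the second inequality, an element of $\ker d$ is equivariant between points of $\{d\mu/d\nu>0\}$. Its restriction to this set therefore extends to an equivariant map.

Let $f_n$ be asymptotically equivariant. Then $df_n\to0$, so there are equivariant maps $m_n$ with $f_n-m_n\to0$ in $L^2(\mu;V')$. By asymptotic equivariance, the convergence also holds in $g_*\mu$-measure for each $g$. Hence it holds in $\nu$-measure. ∎

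### 5.2. A locally compact group

The next result is in the spirit of the Mackey–Weil theorem. A locally compact group is *almost connected* if its quotient by the identity component is compact. Its open subgroups then have finite index.

**Proposition 5.3.** *Let $\nu$ be a measure as in Proposition 5.2. Then there are an infinite finitely generated subgroup $\Lambda\le\Gamma$, a homomorphism $\vartheta$ from $\Lambda$ onto a dense subgroup of an almost connected locally compact group $L$, and a vector $m_0\in\mathcal U$, with the following properties.*

1. *The map $g\mapsto gm_0$ is the composition of $\vartheta$ with a continuous map on $L$.*
2. *Every homomorphism from a finite index subgroup of $\Lambda$ to a countable group with the Haagerup property has finite image.*

*Proof.* Let $m$ be the equivariant map to $\mathcal U$.

*(1) An equivariant kernel.* Let $(\Xi,\mathbb P)$ be the probability-preserving $\Gamma$-space which carries independent isonormal Gaussian processes $G_1,G_2,\dots$ on the real Hilbert space $V$. We take jointly measurable versions, so that $G_i(g\xi,gv)=G_i(\xi,v)$ almost everywhere.

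Let $\mathcal B_n$ be the $\sigma$-algebra on $\Xi\times V$ generated by $\xi$ and the signs of $G_i(\xi,v)$ for $i\le n$. For each fixed $v'$, the law of large numbers gives
$$\frac1n\sum_{i\le n}\operatorname{sgn}(G_i(\xi,v))\,G_i(\xi,v')\to\sqrt{2/\pi}\,\operatorname{Re}\langle v,v'\rangle .$$
So the $\mathcal B_n$ generate the whole $\sigma$-algebra modulo null sets.

Let $C_n(\xi,v)\subset V$ be the set of vectors with the same first $n$ signs as $v$. The kernel
$$k_n(v,v')=\int\frac{1_{C_n(\xi,v)}(v')}{\nu(C_n(\xi,v))}\,d\mathbb P(\xi)$$
is symmetric, and $k_n(v,\cdot)\nu$ is a probability measure.

Fix $g$, and put $r=d(g^{-1}_*\nu)/d\nu$ and $r_n=\mathbb E[r|\mathcal B_n]$. Then
$$\|g_*^{-1}(k_n(gv,\cdot)\nu)-k_n(v,\cdot)\nu\|\le\int r_n^{-1}\,\mathbb E\bigl[|r-r_n|\,\big|\,\mathcal B_n\bigr]\,d\mathbb P(\xi).$$
The integrand is at most $2$, and it tends to $0$ in measure by the martingale convergence theorem. Hence the maps $v\mapsto\sqrt{k_n(v,\cdot)}$ into the Koopman representation $L^2(\nu)$ are asymptotically equivariant.

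By rigidity, they are asymptotic to equivariant maps $\zeta_n$. Each $\zeta_n$ has constant norm, so $\zeta_n-\sqrt{k_n}\to0$ in $L^2(\nu\times\nu)$. Since $k_n$ is symmetric, the symmetric invariant set
$$O=\{(v,v')\mid\zeta_n(v)(v')\,\zeta_n(v')(v)\ne0\}$$
is non-null for large $n$. Let $\kappa_v$ be the normalization of $1_O(v,\cdot)|\zeta_n(v)|^2\nu$. This is an equivariant family of probability measures $\kappa_v\ll\nu$. Moreover, the measure $d\kappa_v(v')d\nu(v)$ is equivalent to its image under the flip.

*(2) Local compactness.* Replace $\nu$ by its image under $v\mapsto(v,\sqrt{d\kappa_v/d\nu},m(v))$, and let $\Omega$ be the support of the image. The measured $\Gamma$-space has not changed. But $\kappa$ and $m$ are now defined, equivariant and uniformly continuous on all of $\Omega$. By ergodicity some orbit is dense in $\Omega$. As the action is isometric, every orbit is dense.

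Put $\kappa'_v=\int\kappa_{v'}\,d\kappa_v(v')$. This family is also equivariant, norm-continuous and absolutely continuous. Choose $a>0$ such that $\|\kappa_v-\kappa_{v_0}\|\le1/4$ whenever $\|v-v_0\|<a$.

Let $r>0$. By the symmetry in (1), we have $v\in\operatorname{supp}\kappa_{v'}$ for almost every $v$ and $\kappa_v$-almost every $v'$. The function
$$v\mapsto\kappa_v\{v'\mid\kappa_{v'}(B(v,r))\ge b\}$$
is invariant, hence essentially constant. It is therefore at least $3/4$ for some $b=b(r)>0$. For every $v_0\in\Omega$, we conclude that
$$\kappa'_{v_0}(B(v,r))\ge b/2\quad\text{for almost every }v\in B(v_0,a).\tag{5.3}$$
At most $2/b$ such balls can be disjoint. So $B(v_0,a)$ is totally bounded, and the closed balls of radius $a/2$ in $\Omega$ are compact. By (5.3), $\kappa'_{v_0}$ also gives positive mass to every neighbourhood of $v_0$.

*(3) The group.* Fix $v_0$ with $m_0:=m(v_0)\in\mathcal U$. Let $\Omega_0$ be the set of points joined to $v_0$ by chains with steps of length at most $a/4$. The infimum of the lengths of such chains is a metric on $\Omega_0$, which agrees locally with the original one. It is proper, because a chain of bounded length can be shortened to one with boundedly many steps. The translates of $\Omega_0$ partition $\Omega$ into open sets.

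Let $\Gamma_0$ be the stabilizer of $\Omega_0$, and let $L'$ be the closure of its image in $\operatorname{Isom}(\Omega_0)$. This group is second countable and locally compact, and it acts properly. Its orbits are closed and dense, so it acts transitively.

By van Dantzig's theorem, the compact stabilizer of $v_0$ lies in an open almost connected subgroup $L\le L'$. Let $\Lambda\le\Gamma_0$ be the preimage of $L$. Then property 1 holds.

The translates of the open set $\Omega_1=Lv_0$ partition $\Omega$, and the stabilizer of $\Omega_1$ is $\Lambda$. Hence $\Lambda$ acts ergodically on $\Omega_1$, and $\Omega$ maps equivariantly to $\Gamma/\Lambda$. As there is no non-zero equivariant map to $\ell^2(\Gamma)$, the group $\Lambda$ is infinite.

*(4) Two properties of $\Omega_1$.*

(a) *If a representation $V_1$ of $\Lambda$ has almost invariant unit vectors $\xi_n$, then $\Omega_1$ maps $\Lambda$-equivariantly to its unit sphere.*

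Take coset representatives $h_k$ of $\Gamma/\Lambda$, including $1$. Define maps into the induced representation $\bigoplus_kh_kV_1$ by $f_n=h_k\xi_n$ on $h_k\Omega_1$. They are asymptotically equivariant. Restrict a nearby equivariant map to $\Omega_1$, project it to $V_1$, and normalize.

(b) *If $\Omega_1$ maps measurably and equivariantly to a countable $\Lambda$-set $J$, then $J$ contains a finite orbit.*

Push $\kappa'_v|_{\Omega_1}$ forward to $p_v\in\ell^1(J)$. This is continuous and $\Lambda$-equivariant in $v$, and $p_{v_0}\ne0$. Choose $\theta\in(0,\max p_{v_0})$ which is not a value of $p_{v_0}$. The non-empty finite set $\{p_v>\theta\}$ is constant near $v_0$.

This set is therefore preserved by $\vartheta^{-1}(U)$, for some symmetric open neighbourhood $U$ of $1\in L$. By density, $\vartheta^{-1}(U)$ generates the preimage of the open subgroup $\langle U\rangle$. This preimage has finite index, which proves (b).

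*(5) Conclusion.* Write $\Lambda$ as an increasing union of finitely generated subgroups $\Lambda_n$, and apply (a) to $\ell^2(\bigsqcup_n\Lambda/\Lambda_n)$. Send a unit vector to the finite set on which its modulus is largest. By (b), some $\Lambda_n$ has finite index. So $\Lambda$ is finitely generated.

Let $\Lambda\to\Lambda''$ be a homomorphism to a countable Haagerup group. Apply (a) to a representation of $\Lambda''$ with almost invariant vectors, whose matrix coefficients vanish at infinity. The image measure is ergodic, so it is supported on the closure of one orbit. The orbits on the unit sphere are closed, and they have finite stabilizers in $\Lambda''$. By (b), the image of $\Lambda$ is finite.

A homomorphism from a subgroup of index $k$ induces a homomorphism $\Lambda\to(\Lambda'')^k\rtimes\mathfrak S_k$. The target again has the Haagerup property. This proves property 2. ∎

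### 5.3. The vanishing theorem

**Proposition 5.4.** *Under Assumption 3.2, there are no $\Lambda$, $L$ and $m_0$ as in Proposition 5.3.*

*Proof.* Suppose that they exist. After passing to a subgroup of index at most two and to the closure of its image, we may assume that $\Lambda$ preserves the orientation. We normalize $m_0$.

Take a convex combination $\mathsf m$ of the measures $|gm_0|^2$, $g\in\Lambda$, with positive coefficients. It is non-atomic and $\Lambda$-quasi-invariant. By property 1, the map $g\mapsto g_*\mathsf m$ extends to a norm-continuous map $l\mapsto l\mathsf m$ on $L$. If the coefficient of $g=1$ is close enough to $1$, then $\mathsf m(I)>9/10$ for some interval $I$.

Choose $x_0\in I$ such that both components of $I\setminus\{x_0\}$ have mass greater than $2/5$, and such that every one-sided neighbourhood of $x_0$ has positive mass. Put $B=\mathcal L^+_{x_0}$. Let $U$ be a symmetric open neighbourhood of $1\in L$ on which $\|l\mathsf m-\mathsf m\|<1/10$.

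If $\vartheta(g)\in U$, then both components of $\mathcal L\setminus\{gx_0\}$ have mass greater than $3/10$. So both meet $I$, and therefore $gx_0\in I$. By (3.1), one of the sets $gB$ and $B$ contains the other.

The function $\psi(l)=(l^{-1}\mathsf m)(B)$ is continuous on $L$, and $\psi(\vartheta g)=\mathsf m(gB)$. It follows that
$$\mathsf m(gB\,\triangle\,g'B)=|\psi(\vartheta g)-\psi(\vartheta g')|\qquad\text{if }\vartheta(g^{-1}g')\in U .$$
Hence $g\mapsto gB$ extends to a continuous map $l\mapsto B_l$ from $L$ to the measure algebra of $\mathsf m$. We have $\mathsf m(B_l)=\psi(l)$, and the sets $B_l$ and $B_{l'}$ are nested whenever $l^{-1}l'\in U$.

Moreover,
$$B_l\subset B_{l'}\quad\Longrightarrow\quad B_{kl}\subset B_{kl'}\quad\text{for all }k\in L.\tag{5.4}$$
For $k\in\vartheta(\Lambda)$ this follows from quasi-invariance, and in general from continuity. Thus the fibres of $l\mapsto B_l$ are the cosets of a closed subgroup $H$. The function $\psi$ descends to a locally injective continuous function on $L/H$.

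By the Gleason–Yamabe theorem [MZ], $U$ contains a compact normal subgroup $K$ such that $L/K$ is a Lie group with finitely many components. The sets $B_k$ with $k\in K$ are nested, and one of them is the largest. By (5.4), each of them is the largest. So $K\subset H$, and $L/H$ is a manifold. Since it carries a locally injective continuous function, its dimension is at most one.

*Dimension zero.* The finite index subgroup $\vartheta^{-1}(H)$ preserves $B$ up to null sets. It fixes $x_0$. Indeed, if $gx_0\ne x_0$, then a small interval around $x_0$ lies inside or outside $gB$, whereas $B$ cuts that interval into two non-null parts. By Assumption 3.2, a finite index subgroup of $\Lambda$ maps onto $\mathbb Z$. This contradicts property 2.

*Dimension one.* The identity component of $L/K$ acts transitively on a line or a circle. By Lie's classification [Ghy, Section 4.1], its effective quotient is locally isomorphic to $\mathbb R$, to the affine group of the line, or to $SL_2(\mathbb R)$. It therefore maps onto the circle group or onto $PSL_2(\mathbb R)$.

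So a finite index subgroup of $\Lambda$ has dense, and hence infinite, image in one of these two groups. Every countable subgroup of $GL_2$ over a field has the Haagerup property [GHW]. The same is then true of this image, which again contradicts property 2. ∎

*Proof of Theorem 3.4.* By Propositions 5.2, 5.3 and 5.4, the constant function $1$ is attained for every choice of the edges and of $X$. Apply Proposition 3.6. ∎

## 6. Assembly maps

It remains to pass from the vanishing theorem to the conjecture. Let $\mathcal P\subset KK^{\mathcal G}$ be the localizing subcategory generated by the proper $\mathcal G$-algebras.

**Fact 6.1** ([BP]). *For a second countable Hausdorff étale groupoid $\mathcal G$, the map $\mu_A$ is bijective for every $A\in\mathcal P$.*

**Theorem 6.2.** *Under Assumption 3.2, $\mathcal P=KK^{\mathcal G}$. Consequently, for every separable $\mathcal G$-algebra $A$, the map $\mu_A$ is bijective and $A\rtimes_{\max}\mathcal G\to A\rtimes_r\mathcal G$ is a $KK$-equivalence.*

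*Proof.* Let $B$ be induced from a finite subgroup $H\le\Gamma$. Then $c^*B$ is an algebra over the étale groupoid $\mathcal H=\mathcal G\ltimes(T\times\Gamma/H)$.

The isotropy groups of $\mathcal H$ are finite. Its orbits are the fibres of the map $(x,gH)\mapsto Hg^{-1}\ell(x)\in H\backslash\mathcal L$, so they are closed. An étale groupoid with these two properties is amenable [AR]. By Fact 1.2 and a tensor product over $\mathcal H^{(0)}$, the algebra $c^*B$ is a retract of a proper $\mathcal H$-algebra. Such an algebra is also proper for $\mathcal G$. Hence $c^*B\in\mathcal P$.

The functor $c^*$ preserves mapping cones and direct sums, so $c^*\mathsf P\in\mathcal P$ by Fact 2.4(1). Theorem 3.4 gives $C_0(T)\cong c^*\mathsf P$. Tensoring with $A$ over $T$ preserves $\mathcal P$, and so every $A$ lies in $\mathcal P$.

Fact 6.1 now gives the bijectivity of $\mu_A$. The algebras for which the two crossed products are canonically $KK$-equivalent form a localizing subcategory. It contains the proper algebras, which proves the last assertion. ∎

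*Proof of Theorem 1.3.* We may treat each component of the manifold separately. Both conclusions are invariant under Morita equivalence, so they follow from Proposition 3.3 and Theorem 6.2. A transversely analytic foliation has a Hausdorff holonomy groupoid, by the identity theorem. ∎

*Proof of Theorem 1.4.* For the line, take $T=\mathcal L=\mathbb R$. A non-trivial group of orientation-preserving diffeomorphisms with a common fixed point has non-trivial germs at a boundary point of its fixed set. Thurston's theorem then gives Assumption 3.2.

For a group $\Gamma$ acting on the circle, let $\widetilde\Gamma$ be the group of all lifts to $\mathbb R$. Then $S^1\rtimes\Gamma$ is Morita equivalent to $\mathbb R\rtimes\widetilde\Gamma$. ∎

**Remarks 6.3.**

(1) The second conclusion of Theorem 1.3 fails in codimension three. For a suspension of the action of $SL_3(\mathbb Z)$ on $\mathbb T^3$, the Kazhdan projection has a non-zero class in the full crossed product and vanishes in the reduced one.

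(2) The Hausdorff condition enters through Proposition 3.3. Transverse differentiability enters there and in step (2) of Proposition 5.2. We make no claim about foliations which are only continuous.

(3) Theorem 1.4 concerns the transformation groupoid. It does not assert the conjecture for the acting group itself.
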